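\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Weyl}{Weyl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pui}{\frac{n-2}{2}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}

\title[Exponential multiplicity and a sharp Harnack inequality]{Exponentially many
sign-changing solutions and a sharp Harnack inequality for the Yamabe equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study sign-changing solutions of the Yamabe equation at arbitrarily large energy, in
dimensions $n\ge11$. Every closed manifold admitting positive scalar curvature is shown to
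carry an open set of metrics for which the number of solutions grows at least exponentially
with the energy. On a nontrivial spherical space form, this set contains all small
deformations of the standard metric in any fixed direction that is not infinitesimally
conformally flat. We also prove that, if the Weyl tensor vanishes nowhere, then all solutions
satisfy $\max u\le C(1+\max u^-)^{(n-2)/(n-10)}$, whatever their energy. We determine the
best asymptotic constant in this inequality and show that our solutions achieve it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and statements of the main results}

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge3$. We
consider solutions of arbitrary sign of the Yamabe equation
\begin{equation}\label{Y}
L_gu:=\Delta_gu+c_n\Scal_gu=|u|^{p-1}u\quad\text{in }M,
\end{equation}
where $\Delta_g:=-\operatorname{div}_g\nabla$, $c_n:=\frac{n-2}{4(n-1)}$ and
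$p:=2^*-1=\frac{n+2}{n-2}$. The \emph{energy} of $u$ is $E(u):=\int_M|u|^{2^*}dv_g$. A
solution is \emph{non-degenerate} if $L_g-p|u|^{p-1}$ is injective, and $g$ is of
\emph{positive Yamabe type} if $L_g$ is coercive. We write $u^\pm:=\max(\pm u,0)$ and
\[
B(y):=\Big(1+\frac{|y|^2}{n(n-2)}\Big)^{-\pui},\qquad S:=\int_{\R^n}B^{2^*}dy .
\]

Premoselli and V\'etois \cite{PV} described the lowest level at which sign-changing solutions
can blow up, namely $S$ plus the energy of a Yamabe minimizer. For $n\ge11$ they constructed
metrics for which blow-up takes place at this level, and they proved that it does not when
$\Weyl_g$ has no zero. Their metrics have infinitely many solutions, but they are very
special, since the Weyl tensor vanishes to infinite order at a point. Two questions arise once
the restriction on the energy is removed. How many solutions can a metric without symmetries
have, in a way that survives perturbations? And does a nonvanishing Weyl tensor still control
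the solutions? Our first result addresses the first question.

\begin{theorem}\label{Th1}
Let $n\ge11$. Let $g_0$ be a metric of positive Yamabe type on $M$ which has a non-degenerate
positive solution and is locally conformally flat in an open set $\Omega\subset M$. Let $h$ be
a smooth symmetric $2$-tensor with compact support in $\Omega$ such that
$\dot W:=\frac{d}{dt}\big|_{t=0}\Weyl_{g_0+th}$ is not identically zero. Then there exist
$\eps_0,C>0$ and $m\in\mathbb N$ with the following property. If $0<\eps<\eps_0$ and $g$ is a
smooth metric such that
\begin{equation}\label{nbhd}
\|g-g_0-\eps h\|_{C^m(M)}\le\eps^2,
\end{equation}
then for every $k\ge1$, equation \eqref{Y} has at least $2^{k-1}$ pairs $\pm u$ of solutions
with $E(u)\le Ck$ and at least $k+1$ nodal domains.
\end{theorem}

The number $\eps_0$ does not depend on $k$. Thus each of these metrics has at least
$2^{E/C-2}$ sign-changing solutions of energy at most $E$, for all $E\ge C$. One may take
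$\Omega=M$ and let $g_0$ be the standard metric of $\mathbb S^n/\Gamma$, $\Gamma\ne\{Id\}$,
whose constant solution is non-degenerate \cite[Proposition~2.2]{PV}. More generally, suitable
data $(g_0,\Omega,h)$ exist on every manifold admitting positive scalar curvature, and for
$n\le24$ the resulting metrics are $C^1$-dense among those of positive Yamabe type
(Proposition~\ref{examples}).

The second result is an a priori estimate that involves neither the energy nor the sign of the
Yamabe invariant. With $\mathrm B$ denoting Euler's beta function, we let
\begin{equation}\label{theta}
\theta_n:=\frac{n(n-2)}{24(n-1)}\,\mathrm B\Big(\frac{n+2}2,\frac{n-6}2\Big).
\end{equation}

\begin{theorem}\label{Th2}
Let $n\ge10$ and let $g$ be any smooth metric on $M$. Let $(u_k)_k$ be solutions of \eqref{Y}
such that $\max u_k=u_k(\xi_k)\to\infty$ and $\xi_k\to\xi$. Then
\begin{equation}\label{harnack}
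\liminf_{k\to\infty}\ \frac{\max u_k^-}{(\max u_k)^{\frac{n-10}{n-2}}}\ \ge\
\theta_n|\Weyl_g(\xi)|_g^2 .
\end{equation}
\end{theorem}

For $n=10$ we have $\theta_{10}=\frac5{567}$, which is the constant found in
\cite[Theorem~1.2]{PV} at the lowest energy level. In higher dimensions we obtain a Harnack
inequality between the two signs of a solution.

\begin{corollary}\label{Cor}
Assume that $n\ge11$ and that $\Weyl_g$ vanishes nowhere. There exists $C>0$ such that every
solution of \eqref{Y} satisfies
\begin{equation}\label{supinf}
\max u\le C\big(1+\max u^-\big)^{\frac{n-2}{n-10}} .
\end{equation}
For all $\Lambda,\delta>0$, the set of solutions with $u\ge-\Lambda$ and the set of solutions
with $E(u^-)\le S-\delta$ are compact in $C^2(M)$. In particular, no blow-up occurs below the
energy $2S$.
\end{corollary}

The last assertion contains the compactness theorem of \cite{PV} for nonvanishing Weyl tensor,
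because a Yamabe minimizer then has energy less than $S$. The solutions of Theorem~\ref{Th1}
show that neither the exponent nor the constant in \eqref{harnack} can be improved.

\begin{theorem}\label{Th3}
Let $g$ be as in Theorem~\ref{Th1}, with nowhere vanishing Weyl tensor. For the conformal
metric $|\Weyl_g|_g\,g$, whose Weyl tensor has norm $1$, equality holds in \eqref{harnack}
along a sequence of solutions.
\end{theorem}

The additional assumption is generic by Thom's transversality theorem, since the bundle of
Weyl tensors has rank larger than $n$. We stress that Theorem~\ref{Th1} is perturbative. We do
not prove exponential growth for a $C^\infty$-dense set of metrics, and we do not decide
whether every metric has infinitely many solutions.

\subsection{Review of the literature and outline of the paper}

On the round sphere, infinite families of sign-changing solutions go back to Ding \cite{Ding}
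and del Pino--Musso--Pacard--Pistoia \cite{dPMPP}; see \cite{LiSun,NP} for recent work. On
other manifolds, Clapp--Fern\'andez \cite{CF} obtained multiplicity under symmetry
assumptions. Without symmetry, Ammann--Humbert \cite{AH} found one sign-changing solution when
$n\ge11$ and $g$ is not locally conformally flat, by minimizing the second conformal
eigenvalue. This method can fail when $n\le10$ \cite{PV3}. We refer to \cite{Tav} for a survey.
We know of no earlier exponential lower bound on the number of solutions of \eqref{Y}.

Compactness of positive solutions when $\Weyl_g\neq0$ is due to Li--Zhang \cite{LZ} and Marques
\cite{Mar}; see \cite{KMS,Bre} for general metrics. Solutions with bounded negative part were
first considered by Premoselli--V\'etois \cite{PV1}, who proved their compactness for $n\ge7$
when the potential is strictly smaller than $c_n\Scal_g$. Corollary~\ref{Cor} is a
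quantitative result of this kind for the geometric potential. It fails on the round sphere, as
the solutions of \cite{dPMPP} show.

Our solutions are towers of clusters of bubbles. Towers \cite{PiVe,MPV,Pre} and clusters
\cite{RV,PiVa} are known for perturbations of \eqref{Y}, where the parameter must be small in
terms of the number of bubbles. The balance between the Weyl tensor and a background of the
opposite sign is the one used in \cite{PV}, and our bubbles are those of
Esposito--Pistoia--V\'etois \cite{EPV}. The new observation is that this balance reproduces
itself. The peak of a bubble is a high background on which one or two much smaller bubbles of
the opposite sign can be placed, and the small parameter improves at each step. The process can
therefore be repeated indefinitely for a fixed metric, with a binary choice at each step.

Section~\ref{S2} describes the configurations of bubbles. In Section~\ref{S3} we carry out a
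Lyapunov--Schmidt reduction that is uniform in their number, and in Section~\ref{S4} we prove
Theorems~\ref{Th1} and~\ref{Th3}. Section~\ref{S5}, which is independent of the construction,
contains the proofs of Theorem~\ref{Th2} and Corollary~\ref{Cor}.

\section{The geometric setting and admissible configurations}\label{S2}

Throughout the paper, $f(s):=|s|^{p-1}s$, $\delta_0$ is the Euclidean metric, and
\[
\kappa:=\int_{\R^n}B^pdy,\qquad \nu:=\frac{c_n}{24n}\int_{\R^n}|y|^2B^2dy,\qquad
b_0:=\big(n(n-2)\big)^{\pui}.
\]
Thus $B(y)\sim b_0|y|^{2-n}$ at infinity, and $\kappa=(n-2)b_0|\mathbb S^{n-1}|$. Integration
in polar coordinates gives
\begin{equation}\label{theta2}
\theta_n=\frac{8\nu}{(n-2)\kappa}.
\end{equation}
We use the conformal normal coordinates of Lee and Parker \cite{LP}. For each $\xi\in M$ there
is a metric $g_\xi=\Lambda_\xi^{p-1}g$, depending smoothly on $\xi$, with
$\Lambda_\xi(\xi)=1$, such that in $g_\xi$-normal coordinates at $\xi$,
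\begin{equation}\label{LP}
\det g_\xi=1+O(|x|^{N}),\quad \Scal_{g_\xi}=O(|x|^2),\quad
\Delta_{g_\xi}\Scal_{g_\xi}(\xi)=\tfrac16|\Weyl_g(\xi)|_g^2 .
\end{equation}
Here $N\ge n+2$ is fixed. One may also require that $\nabla\Lambda_\xi(\xi)=0$.

\subsection{Examples}

\begin{proposition}\label{examples}
Let $n\ge11$. If $M$ admits a metric of positive scalar curvature, then there exist $g_0$,
$\Omega$ and $h$ as in Theorem~\ref{Th1}. If $n\le24$, such metrics $g_0$ are $C^1$-dense among
metrics of positive Yamabe type.
\end{proposition}

\begin{proof}
Follow a path of metrics from positive to negative Yamabe type. As the first metric of zero
type is approached, the minimizing solutions $u$ tend uniformly to zero. The second eigenvalue
of $L_g-pu^{p-1}$ is then positive, while the first is negative, as one sees by testing against
$u$. Hence $u$ is non-degenerate. For $n\le24$, non-degeneracy is generic by
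\cite[Theorem~10.3]{KMS}.

Given $g$ with a non-degenerate positive solution, use a cutoff function to replace $g$ by
$\delta_0$ in a normal coordinate ball of radius $r$, leaving it unchanged outside the ball of
radius $2r$. As $r\to0$, the new metrics converge to $g$ in $C^1$ with bounded curvature, so
their conformal Laplacians converge to $L_g$ as operators from $H^1$ to $H^{-1}$. The solution
persists by the implicit function theorem. Finally, let $h$ be a cutoff of
$W_{ikjl}x_kx_l$ in the flat ball, where $W\ne0$ is an algebraic Weyl tensor.
\end{proof}

\subsection{The bubbles}

Until the end of Section~\ref{S4}, $g$ satisfies \eqref{nbhd} with $m$ large, and
\[
\gamma:=\frac{n-2}{n-10}.
\]
Since $n\ge11$, we have $1<p<2$ and $p<\gamma<n$. Constants are independent of $\eps$, of $g$
and of the number of bubbles. Unless stated otherwise, $o(1)$ tends to $0$ as $\eps\to0$, with
the same uniformity.

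Let $u_*$ be the given solution for $g_0$. The function $\varpi:=u_*|\dot W|^{-(n-2)/4}$ is
smooth and proper on $\{\dot W\ne0\}$. We fix a nonempty sublevel set $D:=\{\varpi\le c\}$,
where $c$ is a regular value. It is a compact manifold with possibly empty boundary. On a fixed
neighborhood $D'$ of $D$ we have $\eps^{-1}|\Weyl_g|_g=|\dot W|+O(\eps)$ in $C^{m-2}$. After a
conformal change that is bounded in $C^{m-2}$, we may therefore assume that
\begin{equation}\label{gauge}
|\Weyl_g|_g\equiv\eps\quad\text{in }D'.
\end{equation}
By the implicit function theorem, \eqref{Y} has a positive, uniformly non-degenerate solution
$u_0$, and $u_0=\varpi+o(1)$ in $C^2(D')$.

For $\xi\in D'$, we choose $g_\xi$ as follows. We multiply the metric in \eqref{nbhd} by the
conformal factor that makes $g_0$ flat near $\xi$, normalized by its $1$-jet at $\xi$. We then
apply the construction of \cite{LP}, which depends smoothly on a finite jet of the metric and
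leaves flat metrics unchanged. Finally we multiply by a constant so that $\Lambda_\xi(\xi)=1$.
In normal coordinates on a ball of fixed radius we then have $g_\xi=\exp(H)$, where $H$ is
$O(\eps)$ with as many derivatives in $(x,\xi)$ as we need, $H=O(\eps|x|^2)$, $H(x)x=0$ and
$\tr H=O(\eps|x|^N)$.

Let $\chi$ be a radial cutoff function supported in this ball and equal to $1$ near $0$. In
these coordinates we define
\[
U=U_{\xi,\lambda}:=\Lambda_\xi\,\chi(x)\,\lambda^{-\pui}B(x/\lambda),\qquad R:=L_gU-U^p .
\]
We let $\partial_0:=\lambda\partial_\lambda$, $\partial_l:=\lambda\partial_{\xi^l}$ for
$1\le l\le n$, and $Z_l:=\partial_lU$. We also set
\[
a:=\lambda^{\pui},\qquad \varrho:=\lambda+d_g(\cdot,\xi),\qquad \bar U:=a\varrho^{2-n},\qquad
\iota_0:=0,\qquad \iota_l:=1\ \ (l\ge1).
\]
We equip $H^1(M)$ with the scalar product $\langle u,v\rangle:=\int_MvL_gu\,dv_g$, and let
$I(u):=\frac12\|u\|^2-\frac1{2^*}E(u)$. Thus $\nabla I(u)=u-L_g^{-1}f(u)$.

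\begin{lemma}\label{onebubble}
We have
\begin{gather}
|Z_l|\le C(\lambda/\varrho)^{\iota_l}\bar U,\qquad
|L_gZ_l|+|L_g\partial_{l'}Z_l|\le C(\bar U^p+\bar U),\label{Zest}\\
|R|+|\partial_lR|\le C\eps\varrho^2\bar U+Ca,\label{Rest}\\
I(U)=\frac Sn-\nu\eps^2\lambda^4+O(\eps^2\lambda^5+a^2).\label{Iest}
\end{gather}
The remainder in \eqref{Iest} obeys the same bound after applying $\lambda\partial_\lambda$ or
$\partial_\xi$.
\end{lemma}

\begin{proof}
On radial functions, $\Delta_{g_\xi}=\Delta_{\delta_0}-\frac12\partial_r(\tr H)\partial_r$.
Together with conformal invariance and $\Scal_{g_\xi}=O(\eps|x|^2)$, this gives \eqref{Zest},
\eqref{Rest} and
\[
I(U)=\frac Sn+\frac{c_n}2\int\Scal_{g_\xi}\chi^2\lambda^{2-n}B(x/\lambda)^2dx+O(a^2).
\]
The scalar curvature is the sum of $\partial_i\partial_jH_{ij}+\Delta_{\delta_0}\tr H$ and of a
function that is $O(\eps^2)$ in $C^3$. Since $x_i\partial_jH_{ij}=-\tr H$, the divergence
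theorem shows that the mean of the first part over $\{|x|=r\}$ is $O(\eps r^{N-2})$. By
\eqref{LP} and \eqref{gauge}, the mean of $\Scal_{g_\xi}$ is therefore
$-\eps^2r^2/(12n)+O(\eps^2r^3+\eps r^{N-2})$. This expansion can be differentiated in $\xi$,
and \eqref{Iest} follows.
\end{proof}

\subsection{Admissible configurations}

Let $K,K'>1$ be constants, which are chosen in Proposition~\ref{crit}. A \emph{word} is a
sequence $(q_1,\dots,q_k)\in\{1,2\}^k$ with $q_1=1$. A configuration of this type has $k$
\emph{levels}, and level $j$ consists of $q_j$ bubbles $U_b=U_{\xi_b,\lambda_b}$. The first
bubble of level $j-1$ is the \emph{parent} of level $j$. We denote its center by $\zeta_j$ and
its scale by $\mu_j$, and we let $\mu_1:=1$. We define
\[
e_j:=(\eps^2\mu_j^4)^\gamma,\qquad \ell_j:=\mu_je_j^{\frac2{n-2}},\qquad
d_j:=\mu_je_j^{\frac1n},
\]
so that
\begin{equation}\label{balance}
\eps^2\ell_j^4=(\ell_j/\mu_j)^{\pui}=e_j .
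\end{equation}
The configuration is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item The scales at level $j$ are $\lambda_b=t_b\ell_j$, with $t_b\in[1/K,K]$.
\item The center of the bubble of level $1$ lies in $D$. The other centers are expressed in
$g$-normal coordinates at this point.
\item If $j\ge2$ and $q_j=1$, the center is $\zeta_j+\mu_jX_j$, with $|X_j|\le1$.
\item If $q_j=2$, the two centers are
\begin{equation}\label{pair}
\xi_1=\zeta_j+\mu_jX_j+\frac{a_2d_jY_j}{a_1+a_2},\qquad
\xi_2=\zeta_j+\mu_jX_j-\frac{a_1d_jY_j}{a_1+a_2},
\end{equation}
with $|X_j|\le1$ and $1/K'\le|Y_j|\le K'$.
\end{itemize}
Since $e_1=\eps^{2\gamma}$ and $e_{j+1}$ is comparable to $e_j^\gamma$, we have
\begin{equation}\label{sum}
j\le C|\ln e_j|\quad\text{and}\quad\sum_jj\,e_j^s=o(1)\quad\text{for every }s>0 .
\end{equation}
We let $\sigma_j$ be the sum of the bubbles of level $j$, and
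\[
\cU_j:=u_0+\sum_{i\le j}(-1)^i\sigma_i,\qquad
\cK_j:=\operatorname{span}\{Z_{b,l}:\ b\text{ of level}\le j,\ 0\le l\le n\}.
\]
We denote by $\Pi_j$ the orthogonal projection onto $\cK_j^\perp$. Note that
$|\cU_j|\le C\ell_j^{-(n-2)/2}$. If $b$ has level $j$ and $b'\ne b$ has level $i\le j$, then
\eqref{Zest} gives
\begin{equation}\label{gram}
|\langle Z_{b',l'},Z_{b,l}\rangle|\le Ce_j,\quad\text{and}\quad
|\langle Z_{b',l'},Z_{b,l}\rangle|\le C(\ell_j/\ell_i)^{\pui+\iota_l}\ \text{ if }i<j .
\end{equation}
By \eqref{sum}, the Gram matrix of the $Z_{b,l}$ and its inverse are uniformly bounded on
$\ell^2$.

\section{Proof of Theorem \ref{Th1} -- Part 1: A Lyapunov--Schmidt reduction}\label{S3}

We denote by $\|\cdot\|_*$ the norm of $L^{2n/(n+2)}(M)$. When a level $j$ is fixed, we write
$\mu,e,\ell,d,\sigma$ for $\mu_j,e_j,\ell_j,d_j,\sigma_j$, and we let $A:=\mu^{-(n-2)/2}$. For
a bubble $b$ of this level, $b'$ denotes the other one. Terms involving $b'$ are absent if
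$q_j=1$.

\subsection{The error created by one level}

\begin{lemma}\label{error}
Fix a level and let $v$ be a function such that $|v|\le CA$. Define $V_b:=v-U_{b'}$ and
$\cE:=f(v-\sigma)-f(v)+U_b^p+U_{b'}^p$. Then
\begin{gather}
\|\cE\|_*+\|(f'(v-\sigma)-f'(U_b))Z_{b,l}\|_*+\|R_b\|_*+\|\partial_lR_b\|_*\le Ce^{p/2},
\label{err1}\\
\int_M|\cE-f'(U_b)V_b|\,|Z_{b,l}|\,dv_g\le Ce^{\frac{n+\iota_l}{n-2}}.\label{err2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal B_b$ be the ball of center $\xi_b$ and radius $r:=c\sqrt{\mu\ell}$. Note that
$r/d=o(1)$. If $c$ is small, then $|V_b|\le CA$ and $U_b\ge2|V_b|$ in $\mathcal B_b$, while
$\bar U_b\le CA$ outside $\mathcal B_b$. Taylor's formula and $p<2$ show that the first two
functions in \eqref{err1} are bounded by
\[
C\sum_{\beta\in\{b,b'\}}\min\big(\bar U_\beta^{p-1}A,\ A^{p-1}\bar U_\beta\big).
\]
Since $n>6$, the norm of this function is $O((\ell/\mu)^{(n+2)/4})=O(e^{p/2})$. Since $n>10$,
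\eqref{Rest} bounds the last two norms by $C(\eps\ell^4+\ell^{(n-2)/2})$. This is $O(e^{p/2})$
because $\eps\ell^2=e^{1/2}$ and $\ell\le e^{2/(n-2)}$.

Similarly, $|\cE-f'(U_b)V_b|$ is at most $CA^p$ in $\mathcal B_b$ and at most
$CA^{p-1}(\bar U_b+\bar U_{b'})+C\bar U_b^{p-1}A$ outside. By \eqref{Zest}, each of these terms
contributes $O((\ell/\mu)^{n/2}(\ell/r)^{\iota_l})$ to the integral, which gives \eqref{err2}.
\end{proof}

With the same notation, we have the identity
\begin{equation}\label{incr}
\nabla I(v-\sigma)-\nabla I(v)=-L_g^{-1}(R_b+R_{b'}+\cE).
\end{equation}

\subsection{The linear problem}

\begin{lemma}\label{linear}
Let $T\varphi:=L_g^{-1}(f'(\cU_j)\varphi)$. For small $\eps$, we have $\|T\|\le C$, and
$\Pi_j(Id-T)$ has a uniformly bounded inverse on $\cK_j^\perp$.
\end{lemma}

\begin{proof}
We regard $U_0:=u_0$ as a bubble of level $0$ and scale $1$, with no associated functions
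$Z_{0,l}$. We define $P_b:H^1(M)\to L^2(M)$ by $P_b\varphi:=\sqrt{f'(U_b)}\,\varphi$, and we
let $P:=(P_b)_b$ take values in the direct sum of copies of $L^2(M)$. In this proof, $b$ and
$b'$ are arbitrary distinct bubbles. Since $p-1<1$,
\[
\Big|f'(\cU_j)-\sum_bf'(U_b)\Big|\le C\sum_{b\ne b'}(U_bU_{b'})^{\frac{p-1}2}.
\]
Each term on the right has $L^{n/2}$-norm at most $Ce_i^s$ for some $s=s(n)>0$, where $i$ is
the larger of the two levels. Hence $\|T-P^*P\|=o(1)$ by \eqref{sum}.

The operator $P_bP_{b'}^*$ has kernel at most
$CU_b(x)^{\frac{p-1}2}d_g(x,y)^{2-n}U_{b'}(y)^{\frac{p-1}2}$. We apply the
Hardy--Littlewood--Sobolev inequality, estimating the two weights in $L^{2n}$ and $L^{2n/3}$.
This gives $\|P_bP_{b'}^*\|\le C(\lambda_{b'}/\lambda_b)^{1/2}$. If the two bubbles have the
same level, we cut each weight at distance $d/(4K')$ from its center. The outer parts have
$L^n$-norm $O(\ell/d)$, and the two inner parts give a kernel of Hilbert--Schmidt norm
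$O(\ell^2/d^2)$. By \eqref{sum}, it follows that $\sum_{b\ne b'}\|P_bP_{b'}^*\|=o(1)$. Thus
$PP^*=\operatorname{diag}(P_bP_b^*)+o(1)$, and $\|P\|\le C$.

Next, $Z_{b,l}-P_b^*P_bZ_{b,l}=L_g^{-1}\partial_lR_b$. By \eqref{err1}, the norms of these
functions have sum $o(1)$. With the previous paragraph, this shows that $Id-P^*P$ has norm
$o(1)$ on $\cK_j$. Since $T$ is compact and self-adjoint, it now suffices to bound
$\|\varphi-P^*P\varphi\|$ from below for unit vectors $\varphi\in\cK_j^\perp$.

The non-degeneracy of $B$ \cite{BE} and of $u_0$ gives, for each single bubble and all
$\omega\in L^2(M)$,
\[
\|\omega\|_2\le C\|\omega-P_bP_b^*\omega\|_2+C\sum_l|(\omega,P_bZ_{b,l})_{L^2}|.
\]
We apply this to $\omega=P_b\varphi$, for which
$(\omega,P_bZ_{b,l})_{L^2}=-\langle\varphi,L_g^{-1}\partial_lR_b\rangle$, and sum the squares.
We obtain
\[
\|P\varphi\|\le C\|(Id-PP^*)P\varphi\|+o(1)\le C\|\varphi-P^*P\varphi\|+o(1).
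\]
Since $1\le\|\varphi-P^*P\varphi\|+C\|P\varphi\|$, the lemma follows.
\end{proof}

\subsection{The nonlinear problem}

\begin{proposition}\label{LS}
For small $\eps$, every admissible configuration and every $j\le k$, there is a unique
$\phi_j\in\cK_j^\perp$ in a fixed small ball such that $u_j:=\cU_j+\phi_j$ satisfies
\begin{equation}\label{proj}
\nabla I(u_j)=\sum_{b,l}c^j_{b,l}Z_{b,l}\in\cK_j .
\end{equation}
It is of class $C^1$ with respect to the $\xi_b$ and $\lambda_b$. With $\phi_0:=0$, we have
\begin{gather}
|u_j|+|\phi_j|\le C\ell_j^{-\pui},\label{sup}\\
\|\phi_j-\phi_{j-1}\|\le Ce_j^{p/2},\qquad |c^j_{b,l}|\le Ce_i^{p/2}\ \text{ if $b$ has
level }i.\label{phi}
\end{gather}
If $(\xi,\lambda)$ are the parameters of the first bubble of level $j\ge1$, then
\begin{equation}\label{profile}
(-1)^j\lambda^{\pui}u_j(\xi+\lambda X)=B(|X|_{g(\xi)})+o(1)\quad\text{in }C^2(\{|X|\le3\}).
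\end{equation}
This last $o(1)$ also tends to $0$ as $j\to\infty$ for fixed $\eps$.
\end{proposition}

\begin{proof}
We apply \eqref{incr} and \eqref{err1} with $v=(-1)^{i-1}\cU_{i-1}$ for $i\le j$. This gives
$\|\nabla I(\cU_j)\|\le C\sum_ie_i^{p/2}=o(1)$. Since $p<2$, we have
$\|f'(\cU_j+\phi)-f'(\cU_j)\|_{n/2}\le C\|\phi\|^{p-1}$. By Lemma~\ref{linear}, the contraction
principle and the implicit function theorem then give $\phi_j$, with $\|\phi_j\|=o(1)$ and
$c^j_{b,l}=o(1)$. They also give, for all $\phi\in\cK_j^\perp$ in the small ball,
\begin{equation}\label{stab}
\|\phi-\phi_j\|\le C\|\Pi_j\nabla I(\cU_j+\phi)\| .
\end{equation}

On balls of radius $\delta\ell_j$ with $\delta$ small, $u_j$ has small $L^{2^*}$-norm.
Moreover $|L_gu_j-f(u_j)|\le C\ell_j^{-(n+2)/2}$. The usual $\eps$-regularity estimate gives
\eqref{sup}.

For $b$ of level $j$, \eqref{Zest} and \eqref{sup} give
$|\langle\phi_{j-1},Z_{b,l}\rangle|\le Ce_j$. Hence
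$\|\Pi_j\phi_{j-1}-\phi_{j-1}\|\le Ce_j$. By \eqref{incr} and \eqref{err1} with
$v=(-1)^{j-1}u_{j-1}$, the gradient of $I$ at $\cU_j+\phi_{j-1}$ is within $Ce_j^{p/2}$ of
$\nabla I(u_{j-1})\in\cK_j$. We apply \eqref{stab} to $\phi=\Pi_j\phi_{j-1}$ and obtain the
first estimate in \eqref{phi}, together with
$\|\nabla I(u_j)-\nabla I(u_{j-1})\|\le Ce_j^{p/2}$. Inverting the Gram matrix and summing over
the levels from $i$ to $j$ gives the second estimate.

Finally, $u_j=u_{j-1}+(-1)^j\sigma_j+(\phi_j-\phi_{j-1})$. By \eqref{sup} and \eqref{phi},
\eqref{profile} holds in $L^{2^*}(\{|X|\le4\})$. Elliptic estimates for \eqref{proj} improve
this to $C^2$.
\end{proof}

We define the reduced energy $F:=I(u_k)$. Differentiating the orthogonality conditions gives,
for $b$ of level $j$,
\begin{equation}\label{dF}
\partial_{b,l}F=(-1)^j\langle\nabla I(u_k),Z_{b,l}\rangle
-\sum_{l'}c^k_{b,l'}\langle\partial_lZ_{b,l'},\phi_k\rangle .
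\end{equation}
Since $\|\phi_k\|=o(1)$ and the Gram matrix is uniformly invertible, all the $c^k_{b,l}$ vanish
at a critical point of $F$. The function $u_k$ then solves \eqref{Y}.

\section{Proof of Theorem \ref{Th1} -- Part 2: Critical points of the reduced
energy}\label{S4}

The next lemma estimates the derivatives of $F$ at level $j$ with errors depending only on
$e_j$, although the earlier levels contribute much more to $F$. We let
\[
\tau:=\min\Big(\frac1{n-2},\frac1\gamma\Big)-\frac1n>0 .
\]

\begin{lemma}\label{grad}
Let $b$ be a bubble of level $j$, $v:=(-1)^{j-1}u_{j-1}$ and $V_b:=v-U_{b'}$. Then
\begin{align}
\lambda_b\partial_{\lambda_b}F&=-4\nu\eps^2\lambda_b^4+\pui\kappa a_bV_b(\xi_b)
+O(e^{1+\tau}),\label{dl}\\
\partial_{\xi_b}F&=\kappa a_b\nabla V_b(\xi_b)+O\big(\mu^{-1}e^{1+\frac1n+\tau}\big).
\label{dx}
\end{align}
\end{lemma}

\begin{proof}
We write $U,Z,a,\iota$ for $U_b,Z_{b,l},a_b,\iota_l$. We call an error \emph{negligible} if it
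is $O(e^{1+\tau}(e^{1/n}\ell/\mu)^\iota)$. Since $\ell/\mu=e^{2/(n-2)}$, both $O(e^p)$ and
$O(e^{(n+\iota)/(n-2)})$ are negligible. We decompose
\[
(-1)^{j-1}u_k=v-\sigma+\psi+\omega,
\]
where $\psi:=(-1)^{j-1}(\phi_k-\phi_{j-1})$ and $\omega$ is the signed sum of the bubbles of
level greater than $j$. By \eqref{phi}, $\|\psi\|\le Ce^{p/2}$. By \eqref{Zest} and
\eqref{sup}, $|\langle\partial_lZ_{b,l'},\phi_{j-1}\rangle|\le Ce$. The last sum in \eqref{dF}
is therefore $O(e^p)$, and it remains to compute
$-\langle\nabla I(v-\sigma+\psi+\omega),Z\rangle$.

\smallskip\noindent\emph{Step 1: the deeper levels.}
Removing $\omega$ changes this quantity by at most
\[
|\langle\omega,Z\rangle|+C\|Z\|_\infty\|\omega\|_p^p
+C\|v-\sigma+\psi\|_{2^*}^{p-1}\|\omega Z\|_{\frac n{n-2}}.
\]
For a deeper bubble $\beta$, let $s:=(\lambda_\beta/\lambda_b)^{(n-2)/2}$. Then
$|\langle U_\beta,Z\rangle|+\|Z\|_\infty\|U_\beta\|_p^p\le Cs$ and
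$\|U_\beta Z\|_{n/(n-2)}\le Cs|\ln s|$. The sums over $\beta$ are dominated by level $j+1$, and
$\|v-\sigma+\psi\|_{2^*}\le Cj$. The change is thus $O(je_{j+1}|\ln e_{j+1}|)$, which is
$O(e^p)$ by \eqref{sum}, because $\gamma>p$.

\smallskip\noindent\emph{Step 2: the correction.}
Let $w:=v-\sigma$ and $\mathcal N:=f(w+\psi)-f(w)-f'(w)\psi$. Then
\[
\langle\nabla I(w+\psi)-\nabla I(w),Z\rangle
=\int_M\big(\psi\,\partial_lR_b+\psi(f'(U)-f'(w))Z-\mathcal NZ\big)dv_g .
\]
The first two terms are $O(e^p)$ by \eqref{err1}. In the ball $\mathcal B_b$ of
Lemma~\ref{error} we have $|w|\ge U/2$, so that $|\mathcal NZ|\le CU^{p-1}\psi^2$. Outside it
we use $|\mathcal N|\le C|\psi|^p$ and $\|Z\|_{L^{2^*}(M\setminus\mathcal B_b)}\le Ce^{1/2}$.
The last term is therefore $O(e^p+e^{(p^2+1)/2})=O(e^p)$.

\smallskip\noindent\emph{Step 3: the main terms.}
By \eqref{incr} and \eqref{err2}, up to a negligible error,
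\begin{equation}\label{main}
-\langle\nabla I(w),Z\rangle=\partial_lI(U)+\partial_l\int_MU^pV_b\,dv_g
+\int_MR_{b'}Z\,dv_g-\langle\nabla I(v),Z\rangle ,
\end{equation}
where $V_b$ is held fixed in the differentiation. The first term is given by \eqref{Iest}, with
a negligible remainder. By \eqref{Rest}, the third term is
$O(a^2d^{6-n}(\ell/d)^\iota)$, which is negligible since $a^2d^{2-n}\le Ce^{1+2/n}$.

For the second term, \eqref{profile} gives $|\nabla^iV_b|\le CA\mu^{-i}$ for $i\le2$ within
distance $d/(2K')$ of $\xi_b$. We cut $V_b$ off at this distance. By \eqref{Zest}, the error is
$O(e(\ell/d)^{2+\iota})$, which is negligible since $\ell/d\le e^{1/(n-2)}$. In
$g_{\xi_b}$-normal coordinates, the integral is that of
$(\chi\lambda_b^{-(n-2)/2}B(x/\lambda_b))^p$ against $\Lambda_{\xi_b}^{-1}V_b$. The derivative
in $\xi_b$ falls on the second factor, whose value at $x=0$ is $V_b(\xi_b)$. Taylor's formula
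shows that the second term equals $\pui\kappa aV_b(\xi_b)$ if $l=0$ and
$\kappa a\lambda_b\partial_{x^l}V_b(\xi_b)$ if $l\ge1$, up to a negligible error.

\smallskip\noindent\emph{Step 4: the earlier multipliers.}
The last term in \eqref{main} vanishes if $j=1$. In general it is $O(e)$ by \eqref{proj},
\eqref{phi} and \eqref{gram}. Steps 1 to 3 then show that
$|\langle\nabla I(u_k),Z_{b,l}\rangle|\le Ce_j$ for every bubble $b$, where $j$ is its level.
We insert \eqref{proj} into this estimate and use \eqref{gram} for the off-diagonal terms. This
gives $|c^k_{b,l}|\le Ce_j$. The same bound holds for all truncated configurations, in
particular for $u_{j-1}$. By \eqref{gram} and \eqref{balance},
\[
|\langle\nabla I(v),Z\rangle|\le C\sum_{i<j}e_i(\ell/\ell_i)^{\pui+\iota}
\le Ce_{j-1}\,e\,(\ell/\mu)^\iota .
\]
This is negligible, since $e_{j-1}\le Ce^{1/\gamma}$.
\end{proof}

\begin{proposition}\label{crit}
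There exist $K,K'$ such that, for small $\eps$ and every word, $F$ has a critical point among
the admissible configurations of this type.
\end{proposition}

\begin{proof}
The admissible configurations form a compact manifold with corners $\mathcal P$, fibered over
$D$. In a local orthonormal frame, its coordinates are the center $\xi^{(1)}\in D$ of the first
bubble and the variables $t_b,X_j,Y_j$.

Varying a coordinate of level $j$ also moves the deeper bubbles. Let $\Theta:=d_j$ for the
variable $Y_j$, and $\Theta:=\mu_j$ for the others. A bubble of level $i>j$ moves with speed
$O(\gamma^{i-j}\Theta)$, and the logarithm of its scale changes with speed $O(\gamma^{i-j})$.
By Lemma~\ref{grad}, it satisfies $|\lambda\partial_\lambda F|\le Ce_i$ and
$|\partial_\xi F|\le Ce_i/\mu_i$. The deeper levels therefore contribute at most
\[
C\Theta\sum_{i>j}\gamma^{i-j}\frac{e_i}{\mu_i}\le C\Theta\frac{e_{j+1}}{\ell_j}
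\le C\frac\Theta{\mu_j}e_j^{\gamma-\frac2{n-2}}
=o\Big(\frac\Theta{\mu_j}e_j^{1+\frac1n}\Big).
\]
Here we used that $\gamma-1=\frac8{n-10}>\frac2{n-2}+\frac1n$.

We now combine Lemma~\ref{grad} with \eqref{balance} and \eqref{profile}, noting that $g$ is
$\delta_0+o(1)$ at the centers. For $j\ge2$, we obtain
\begin{align}
t_b\partial_{t_b}F&=e_j\Big(-4\nu t_b^4+\pui\kappa t_b^{\pui}B(X_j)+o(1)\Big),\label{ft}\\
\partial_{X_j}F&=\kappa e_j\Big(\sum_bt_b^{\pui}\Big)\big(\nabla B(X_j)+o(1)\big).\label{fX}
\end{align}
For $j=1$, the same formulas hold with $X_j$ replaced by $\xi^{(1)}$ and $B$ by $\varpi$. If
$q_j=2$, the weights in \eqref{pair} make the main term of $\partial_{Y_j}F$ a multiple of
$\nabla V_1(\xi_1)-\nabla V_2(\xi_2)$. Hence
\begin{multline}\label{fY}
Y_j\cdot\partial_{Y_j}F=\frac{\kappa a_1a_2}{a_1+a_2}\mu_j^{-\pui}e_j^{\frac2n}
\Big(\nabla^2B(X_j)(Y_j,Y_j)\\
+(n-2)b_0\big(t_1^{\pui}+t_2^{\pui}\big)|Y_j|^{2-n}+o(1)\Big).
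\end{multline}

Since $\pui>4$, we can fix $K$ so that \eqref{ft} is negative for $t_b=1/K$ and positive for
$t_b=K$. The Hessian of $B$ is negative definite on the closed unit ball. We can thus fix $K'$
so that \eqref{fY} is positive for $|Y_j|=1/K'$ and negative for $|Y_j|=K'$. Let
$\partial_-\mathcal P$ be the union of the faces $|X_j|=1$ and $|Y_j|=K'^{\pm1}$. For small
$\eps$, the derivative of $F$ in the outward coordinate direction is negative on these faces.
It is positive on the remaining faces, which are $t_b=K^{\pm1}$ and $\xi^{(1)}\in\partial D$.

Suppose that $F$ has no critical point. A partition of unity then gives a vector field along
which $F$ strictly decreases, and which points strictly outward on the faces of
$\partial_-\mathcal P$ and strictly inward on the others. Its flow deforms $\mathcal P$ onto
$\partial_-\mathcal P$. On the other hand, $\mathcal P$ is a disc bundle with fiber coordinates
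$X_j$ and $|Y_j|$, and $\partial_-\mathcal P$ is the associated sphere bundle. The Thom
isomorphism gives $H_*(\mathcal P,\partial_-\mathcal P;\mathbb Z_2)\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Each of the $2^{k-1}$ words of length $k$ gives a solution $u=\cU_k+\phi_k$ of \eqref{Y}. The
bubbles are almost orthogonal, with scalar products summing to $o(1)$, and $\|\phi_k\|=o(1)$.
Hence $E(u)=\|u\|^2\le Ck$.

Let $(\xi,\lambda)$ be the parameters of the first bubble of level $j$, and let $\Sigma_j$ be
the sphere of center $\xi$ and radius $2\lambda$. All deeper centers lie within distance
$(1+o(1))\lambda$ of $\xi$. Thus $u-u_j=o(1)$ in $L^{2^*}$ on the annulus of radii $3\lambda/2$
and $3\lambda$. By \eqref{profile} and elliptic estimates, $(-1)^ju>0$ on $\Sigma_j$. These
spheres are nested and $u$ is positive somewhere outside $\Sigma_1$, so $u$ has at least $k+1$
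nodal domains.

Suppose finally that two configurations give solutions with $u=\pm u'$. Then
$\|\cU_k\mp\cU_k'\|=o(1)$, and testing against $u_0$ shows that $u=u'$. For any two bubbles,
\[
|\langle U_b,U_\beta\rangle|\le C\rho(b,\beta)^{-\pui},\quad\text{where}\quad
\rho(b,\beta):=\frac{\lambda_b}{\lambda_\beta}+\frac{\lambda_\beta}{\lambda_b}
+\frac{d_g(\xi_b,\xi_\beta)^2}{\lambda_b\lambda_\beta}.
\]
For $b$ in the first configuration, $|\langle\cU_k',U_b\rangle|=S+o(1)$. The scales of the
second configuration decrease at least geometrically, with at most two bubbles per level. It
therefore contains a bubble $\beta$ with $\rho(b,\beta)\le C$. This bubble is unique, because
$1/\rho=o(1)$ for distinct bubbles of one configuration. By symmetry, we obtain a bijection
between the two configurations that changes the scales by bounded factors. Such a bijection
preserves the levels, so the two words are equal.
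\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
We fix $g$. Let $w_k$ be $(-1)^k$ times the solution associated with the word $(1,\dots,1)$ of
length $k$. Let $\lambda$ and $\mu$ be the scales of its last two bubbles. In this proof,
$o(1)$ refers to $k\to\infty$. By \eqref{dx} and \eqref{profile}, we have $X_k=o(1)$. Then
\eqref{dl} and \eqref{theta2} give
\begin{equation}\label{eq}
\mu^{-\pui}=(\theta_n+o(1))\,\eps^2\lambda^{-\frac{n-10}2}.
\end{equation}
By \eqref{profile}, $w_k\ge(1+o(1))\lambda^{-(n-2)/2}$ at the center of the last bubble. On the
other hand,
\[
w_k^-\le\sigma_{k-1}+|u_{k-2}|+|\phi_k-\phi_{k-2}|,
\]
where $u_{k-2}=o(\mu^{-(n-2)/2})$ uniformly and the last term tends to $0$ in $L^{2^*}$.
Moreover $L_gw_k^-\le(w_k^-)^p$ weakly. After rescaling by $\mu$ around any point,
$\eps$-regularity shows that $w_k^-$ is locally bounded. The mean value inequality on small
balls then gives $w_k^-\le(1+o(1))\mu^{-(n-2)/2}$ in $M$, and $w_k^-=o(\mu^{-(n-2)/2})$ outside
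$D'$.

The functions $\bar w_k:=|\Weyl_g|_g^{-(n-2)/4}w_k$ solve the equation for $|\Weyl_g|_g\,g$. By
\eqref{gauge} and \eqref{eq}, they satisfy
$\max\bar w_k^-\le(\theta_n+o(1))(\max\bar w_k)^{(n-10)/(n-2)}$. The reverse inequality is
Theorem~\ref{Th2}.
\end{proof}

\section{Asymptotic analysis at the highest peak and proof of Theorem \ref{Th2}}\label{S5}

\begin{proof}[Proof of Theorem \ref{Th2}]
We define $\lambda_k$ by $\max u_k=\lambda_k^{-(n-2)/2}$. Passing to a subsequence, we may
assume that the quotient in \eqref{harnack} has a finite limit $\bar m$, that is,
\begin{equation}\label{mbar}
\lambda_k^{\pui}\max u_k^-=(\bar m+o(1))\lambda_k^4 .
\end{equation}
We must show that $\bar m\ge\theta_n|\Weyl_g(\xi)|_g^2$. We choose the metrics $g_{\xi_k}$ in
\eqref{LP} with $\nabla\Lambda_{\xi_k}(\xi_k)=0$. In the corresponding normal coordinates, and
omitting the index $k$, we let
\[
w(y):=\lambda^{\pui}(\Lambda_{\xi_k}^{-1}u_k)(\lambda y),\qquad
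\hat g(y):=g_{\xi_k}(\lambda y),\qquad \hat h(y):=c_n\lambda^2\Scal_{g_{\xi_k}}(\lambda y).
\]
Then $\Delta_{\hat g}w+\hat hw=f(w)$ and $\hat h=O(\lambda^4|y|^2)$. Moreover $w(0)=1$ and
$\nabla w(0)=0$. On every ball of radius $o(1/\lambda)$, we have
\begin{equation}\label{twosided}
-(\bar m+o(1))\lambda^4\le w\le1+o(1).
\end{equation}
By the classification of Caffarelli--Gidas--Spruck \cite{CGS}, $w\to B$ in
$C^2_{loc}(\R^n)$. Let $\rho$ be the largest radius in $(0,\lambda^{-4/(n-2)}]$ such that
$|w|\le2B$ in $\{|y|\le\rho\}$. Then $\rho\to\infty$ and $\lambda\rho\to0$. Up to a
subsequence,
\[
\lambda^4\rho^{n-2}\to\alpha\in[0,1].
\]

\smallskip\noindent\emph{Step 1: the function $\phi:=w-B$ is $O(\rho^{2-n})$ in
$\{|y|\le\rho\}$.}
We follow the method of Chen--Lin \cite{CL}, as in \cite{Mar,PV}. Since $B$ is radial,
\eqref{LP} gives
\begin{equation}\label{eqphi}
\Delta_{\hat g}\phi=f(w)-B^p-\hat hw+O\big(\lambda^N|y|^N(1+|y|)^{-n}\big).
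\end{equation}
The last two terms are $O(\lambda^4(1+|y|)^{4-n})$, and $|f(w)-B^p|\le C(1+|y|)^{-4}|\phi|$. On
the boundary of the ball, $\phi=O(\rho^{2-n})$. Let $\Gamma_k$ be the maximum of $|\phi|$ in
the ball. Since $\lambda^4\le\rho^{2-n}$, Green's representation formula gives
\[
|\phi(y)|\le C\Gamma_k(1+|y|)^{-2}+C\rho^{2-n}.
\]
Suppose that $\Gamma_k\rho^{n-2}\to\infty$. The maximum is then attained in a fixed ball, and
$\phi/\Gamma_k$ converges in $C^1_{loc}$ to a nonzero solution of
$\Delta_{\delta_0}\phi_\infty=pB^{p-1}\phi_\infty$ that tends to $0$ at infinity. Such a
solution is a combination of the functions $\partial_iB$ and $Z:=\pui B+y\cdot\nabla B$
\cite[Lemma~2.4]{CL}. Since $\phi_\infty$ and its gradient vanish at $0$, it is zero. This
contradiction proves the claim.

By Step 1 and \eqref{eqphi}, a subsequence of $\rho^{n-2}\phi(\rho x)$ converges locally
uniformly in $\{0<|x|<1\}$ to a bounded harmonic function $H$. This function extends across
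the origin.

\smallskip\noindent\emph{Step 2: we have
$H(0)=-\alpha\theta_n|\Weyl_g(\xi)|_g^2$.}
Let $\eta$ be a radial cutoff function, supported in the open unit ball and equal to $1$ near
$0$, and let $\eta_\rho:=\eta(\cdot/\rho)$. We integrate \eqref{eqphi} against $\eta_\rho Z$.
As this function is radial, all errors due to the metric are $O((\lambda\rho)^N\rho^{2-n})$.
Step 1 gives
\[
\int|f(w)-B^p-pB^{p-1}\phi|\,|\eta_\rho Z|\,dy=O(\rho^{-n}),\qquad
\int|\hat h\phi\,\eta_\rho Z|\,dy=O\big((\lambda\rho)^4\rho^{2-n}\big).
\]
Since $\Delta_{\delta_0}Z=pB^{p-1}Z$, we obtain
\begin{equation}\label{poho}
\int\phi\,\big(Z\Delta_{\delta_0}\eta_\rho-2\nabla Z\cdot\nabla\eta_\rho\big)dy
=-\int\hat hB\,\eta_\rho Z\,dy+o(\rho^{2-n}).
\end{equation}
Let $G(x):=b_0|x|^{2-n}$. Then $Z\sim-\pui G$ at infinity, and $\Delta_{\delta_0}G$ is
$\kappa$ times the Dirac mass at $0$. Since $H$ is harmonic, the left-hand side of \eqref{poho}
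equals $(\pui\kappa H(0)+o(1))\rho^{2-n}$. By \eqref{LP}, the mean of $\hat h$ over
$\{|y|=r\}$ is
\[
-\frac{c_n}{12n}|\Weyl_g(\xi_k)|_g^2\lambda^4r^2+O(\lambda^5r^3).
\]
Moreover $\int|y|^2BZ\,dy=-2\int|y|^2B^2dy$. The integral term on the right-hand side of
\eqref{poho}, with its sign, therefore equals $-(4\nu|\Weyl_g(\xi)|_g^2+o(1))\lambda^4$. The
claim follows from \eqref{theta2}.

\smallskip\noindent\emph{Step 3: $H$ extends to a superharmonic function on $\R^n$, and
$H\ge-\alpha\bar m$.}
The function $\tilde w(x):=\rho^{n-2}w(\rho x)$ satisfies
\begin{equation}\label{eqw}
\Delta_{\tilde g}\tilde w+\tilde h\tilde w=\rho^{-2}f(\tilde w),
\end{equation}
where $\tilde g\to\delta_0$ and $\tilde h\to0$ smoothly on compact sets. By \eqref{twosided},
$\tilde w\ge-\alpha\bar m-o(1)$ on compact sets, so the right-hand side of \eqref{eqw} is at
least $-o(1)$. The weak Harnack inequality shows that $\tilde w$ is bounded in
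$L^q_{loc}(\R^n)$ for some $q>1$. A subsequence converges weakly to a superharmonic function
$\tilde w_\infty\ge-\alpha\bar m$, which equals $G+H$ in the unit ball. Hence
$\tilde w_\infty-G$ is a superharmonic extension of $H$ to $\R^n$. Its lower limit at infinity
is at least $-\alpha\bar m$, and the minimum principle proves the claim.

\smallskip
If $\alpha>0$, then Steps 2 and 3 give $\bar m\ge\theta_n|\Weyl_g(\xi)|_g^2$. It remains to
exclude the case $\alpha=0$.

\smallskip\noindent\emph{Step 4: we have $\alpha>0$.}
Suppose that $\alpha=0$. Then $H\ge0$ and $H(0)=0$, so $H\equiv0$ and $\tilde w_\infty=G$. The
right-hand side of \eqref{eqw} thus tends to $0$ as a distribution away from the origin. Since
its negative part tends to $0$ uniformly, this means that
\[
\int_{\{\rho/4\le|y|\le4\rho\}}|w|^pdy\to0 .
\]
We now use that $\xi_k$ is a global maximum point. By \eqref{twosided}, $|w|\le2$ in this
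annulus, so the integral of $|w|^{2^*}$ also tends to $0$. Equivalently, the potential
$\rho^{-2}|\tilde w|^{p-1}$ in \eqref{eqw} tends to $0$ in $L^{n/2}(\{1/4\le|x|\le4\})$. By the
Brezis--Kato estimate, $\tilde w$ is bounded in $L^q(\{1/2\le|x|\le2\})$ for every finite $q$.
Then \eqref{eqw} shows that $\tilde w\to b_0$ uniformly on the unit sphere.

However, $\alpha=0$ implies that $\rho<\lambda^{-4/(n-2)}$ for large $k$. By the maximality of
$\rho$, there is a point of the unit sphere at which $|\tilde w|=2b_0+o(1)$. This contradiction
completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
A sequence violating \eqref{supinf} would contradict Theorem~\ref{Th2}. The compactness of the
set of solutions with $u\ge-\Lambda$ follows from elliptic estimates.

Now let $E(u^-)\le S-\delta$. Testing \eqref{Y} against $(u^-)^{1+2s}$ and letting
$z:=(u^-)^{1+s}$ gives
\[
\frac{1+2s}{(1+s)^2}\|\nabla z\|_2^2\le(S-\delta)^{\frac2n}\|z\|_{2^*}^2+C\|z\|_2^2 .
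\]
For every $\delta'>0$, we also have Aubin's inequality
$S^{2/n}\|z\|_{2^*}^2\le(1+\delta')\|\nabla z\|_2^2+C_{\delta'}\|z\|_2^2$. Choosing $s$ and
$\delta'$ small, we obtain a bound on $u^-$ in $L^{2^*(1+s)}$, and hence in $L^\infty$. We are
then in the previous case. Finally, if $E(u)\le2S-2\delta$, this argument applies to $u$ or to
$-u$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} B. Ammann and E. Humbert, \emph{The second Yamabe invariant}, J. Funct. Anal.
\textbf{235} (2006).

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal.
\textbf{100} (1991).

\bibitem{Bre} S. Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc.
\textbf{21} (2008).

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local
behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math.
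\textbf{42} (1989).

\bibitem{CL} C.-C. Chen and C.-S. Lin, \emph{Estimate of the conformal scalar curvature
equation via the method of moving planes. II}, J. Differential Geom. \textbf{49} (1998).

\bibitem{CF} M. Clapp and J. C. Fern\'andez, \emph{Multiplicity of nodal solutions to the
Yamabe problem}, Calc. Var. Partial Differential Equations \textbf{56} (2017).

\bibitem{dPMPP} M. del Pino, M. Musso, F. Pacard and A. Pistoia, \emph{Large energy entire
solutions for the Yamabe equation}, J. Differential Equations \textbf{251} (2011).

\bibitem{Ding} W. Ding, \emph{On a conformally invariant elliptic equation on $\R^n$}, Comm.
Math. Phys. \textbf{107} (1986).

\bibitem{EPV} P. Esposito, A. Pistoia and J. V\'etois, \emph{The effect of linear perturbations
on the Yamabe problem}, Math. Ann. \textbf{358} (2014).

\bibitem{KMS} M. Khuri, F. C. Marques and R. Schoen, \emph{A compactness theorem for the Yamabe
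problem}, J. Differential Geom. \textbf{81} (2009).

\bibitem{LP} J. Lee and T. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc.
\textbf{17} (1987).

\bibitem{LiSun} Y. Li and L. Sun, \emph{Planar doubling nodal solutions to the Yamabe equation
with maximal rank}, arXiv:2604.02978.

\bibitem{LZ} Y. Y. Li and L. Zhang, \emph{Compactness of solutions to the Yamabe problem. II},
Calc. Var. Partial Differential Equations \textbf{24} (2005).

\bibitem{Mar} F. C. Marques, \emph{A priori estimates for the Yamabe problem in the non-locally
conformally flat case}, J. Differential Geom. \textbf{71} (2005).

\bibitem{MPV} F. Morabito, A. Pistoia and G. Vaira, \emph{Towering phenomena for the Yamabe
equation on symmetric manifolds}, Potential Anal. \textbf{47} (2017).

\bibitem{NP} S. L. N. Neves and A. Pistoia, \emph{Nondegeneracy of low-energy nodal solutions
to the Yamabe equation}, arXiv:2610.40960.

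\bibitem{PiVa} A. Pistoia and G. Vaira, \emph{Clustering phenomena for linear perturbation of
the Yamabe equation}, in: Partial Differential Equations Arising from Physics and Geometry,
Cambridge Univ. Press, 2019.

\bibitem{PiVe} A. Pistoia and J. V\'etois, \emph{Sign-changing bubble towers for asymptotically
critical elliptic equations on Riemannian manifolds}, J. Differential Equations \textbf{254}
(2013).

\bibitem{Pre} B. Premoselli, \emph{Towers of bubbles for Yamabe-type equations and for the
Br\'ezis--Nirenberg problem in dimensions $n\ge7$}, arXiv:2009.01515.

\bibitem{PV1} B. Premoselli and J. V\'etois, \emph{Compactness of sign-changing solutions to
scalar curvature-type equations with bounded negative part}, J. Differential Equations
\textbf{266} (2019).

\bibitem{PV} B. Premoselli and J. V\'etois, \emph{Sign-changing blow-up for the Yamabe equation
at the lowest energy level}, arXiv:2206.08770.

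\bibitem{PV3} B. Premoselli and J. V\'etois, \emph{Nonexistence of minimizers for the second
conformal eigenvalue near the round sphere in low dimensions}, arXiv:2408.07823.

\bibitem{RV} F. Robert and J. V\'etois, \emph{Examples of non-isolated blow-up for
perturbations of the scalar curvature equation on non-locally conformally flat manifolds},
J. Differential Geom. \textbf{98} (2014).

\bibitem{Tav} H. Tavares, \emph{Topics in elliptic problems: from semilinear equations to shape
optimization}, arXiv:2311.08997.

\end{thebibliography}

\end{document}
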